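\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defterm}[1]{\textbf{\emph{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}

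\begin{document}

\title{Ample zero loci with non-convex complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complement of the zero locus of a section of an ample vector bundle of rank $r\geq 2$ need not be $r$-convex. In fact it need not be $(2r-2)$-convex, even if corners are allowed and even after a finite cover. Thus the Hartshorne--Schneider conjecture fails for smooth ample zero loci in every codimension $r\geq 2$. The complements we construct are cohomologically $r$-complete, and can be chosen to be diffeomorphic and Galois conjugate to $r$-complete varieties. In rank two we obtain a bundle of affine lines whose total space is an affine variety and whose base is not $2$-convex.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Zero loci and convexity}

Let $X$ be a smooth complex projective variety of dimension $n$, let $E$ be an ample vector bundle of rank $r$ on $X$, and let $Z$ be the zero locus of a section $s$ of $E$. For $r=1$ the complement $U=X\setminus Z$ is Stein. The expected analogue in higher rank is that $U$ is \emph{$r$-complete} in the sense of Andreotti and Grauert \cite{AG}: it should carry an exhaustion function whose Levi form has at most $r-1$ nonpositive eigenvalues. If this condition is only imposed outside a compact set, $U$ is called \emph{$r$-convex}. When $E$ has a Griffiths positive metric, the function $-\log|s|^2$ shows that $U$ is $r$-complete, and this is how Griffiths \cite{Griffiths} proved a Lefschetz theorem for $Z$. Sommese \cite{Sommese} later proved the Lefschetz theorem in homology for all ample $E$, by an argument which does not produce an exhaustion function on $U$.

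The $r$-convexity of $U$ for smooth $Z$ of codimension $r$ is a special case of the Hartshorne--Schneider conjecture \cite{Hartshorne,Schneider}, according to which the complement of a submanifold of codimension $r$ with ample normal bundle is $r$-convex. Schneider \cite{Schneider} and Fritzsche \cite{Fritzsche} proved this under metric positivity assumptions on the normal bundle. Ample bundles without Griffiths positive metrics have recently been found \cite{DuXie,OpenAI}, and Liu and Wan \cite{LiuWan} have disproved the general form of the conjecture. Their submanifold is the zero section in the projective completion of a rank two bundle on a Hirzebruch surface. It is disjoint from the divisor at infinity, so it cannot be the zero locus of a section of an ample bundle of rank two (see Remark~\ref{rmk:nocompact}). The case of zero loci was therefore left open. We show that it fails in every rank $r\geq 2$.

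\begin{maintheorem}[Theorem \ref{thm:main}]\label{mainthm:zeroloci}
Let $r\geq 2$ and $r<q\leq 2r-1$. For every sufficiently large $n$ there are a smooth rational projective variety $X$ of dimension $n$, an ample vector bundle $E$ of rank $r$ on $X$, and a section of $E$ whose zero scheme $Z$ is smooth and connected of codimension $r$, such that $U=X\setminus Z$ is $q$-complete but not $(q-1)$-convex, even with corners. Moreover, for every surjective holomorphic map $g\colon X'\rightarrow X$ from a compact connected complex manifold, $g^{-1}(U)$ is not $(q-1)$-convex with corners.
\end{maintheorem}

The bound on $n$ is explicit. In rank two any $n\geq 99$ will do; we have not tried to optimize it.

\subsection*{Affine bundles}

A section of $E$ is a fiberwise linear function on the total space of $E^\vee$. The locus where this function equals $1$ is a bundle of affine spaces of dimension $r-1$ over $U$, and it is an affine variety if $E$ is ample. As a result $U$ satisfies the usual cohomological and homotopical consequences of $r$-completeness. Theorem~\ref{mainthm:zeroloci} thus has the following consequence.

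\begin{maintheorem}[Corollary \ref{cor:affine}]\label{mainthm:affine}
For every $r\geq 2$ there is a smooth quasi-projective variety $U$ with the following properties:
\begin{enumerate}
\item $U$ is the base of a torsor under a vector bundle of rank $r-1$ whose total space is an affine variety.
\item $\rH^i(U,\cF)=0$ for every coherent analytic sheaf $\cF$ and every $i\geq r$.
\item $U$ is not $(2r-2)$-convex with corners.
\end{enumerate}
\end{maintheorem}

Counterexamples to the converse of the Andreotti--Grauert vanishing theorem among domains in $\C^n$ have been proposed by Alaoui \cite{Alaoui}. The point of Theorem~\ref{mainthm:affine} is that the geometric condition (1), which is stronger than (2), does not even imply $r$-convexity with corners.

\subsection*{Galois conjugation}

The failure of convexity in our examples cannot be detected by the differential topology of $(X,Z)$ or by its structure as a pair of abstract schemes.

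\begin{maintheorem}[Theorem \ref{thm:galois}]\label{mainthm:galois}
After increasing the lower bound on $n$, the examples of Theorem~\ref{mainthm:zeroloci} can be chosen so that, for some $\sigma\in\Aut(\C)$, the conjugate bundle $E^\sigma$ is Griffiths positive, the conjugate variety $U^\sigma$ is $r$-complete, and the pairs $(X,Z)$ and $(X^\sigma,Z^\sigma)$ are diffeomorphic.
\end{maintheorem}

\subsection*{Outline of the proof}

Following Du and Xie \cite{DuXie}, we use an irreducible family of bundles which contains both a split bundle and ample bundles. Our families live on products of projective lines and are rescaled by power maps; such pullbacks are used on $\bP^1\times\bP^1$ in \cite{OpenAI}. There are two further ingredients:
\begin{enumerate}
\item An obstruction to convexity with corners (Proposition~\ref{prop:obstruction}). It depends only on the normal bundle $E|_Z$ and is open in families. It does not require a neighborhood of $Z$ to be linearizable, which matters because $Z$ is not the zero section of a bundle.
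\item A realization of these bundles as normal bundles of ample zero loci (Section~\ref{sect:ambient}). The split bundle has no sections, and neither do its small deformations. We replace the projective completion by the projective bundle of a nonsplit extension, chosen to be almost nef while its quotient stays slightly negative.
\end{enumerate}

Some questions remain open. We do not know whether there are examples in small dimensions such as $n=r+2$, or whether the complement of an ample zero locus is always $(2r-1)$-complete. We also do not decide whether the Lefschetz theorem for homotopy groups, proved by Okonek \cite{Okonek} for globally generated ample bundles, holds for all ample bundles. Theorem~\ref{mainthm:zeroloci} only shows that it cannot be deduced from $r$-completeness.

\subsection*{Conventions}

Varieties are defined over $\C$ and are identified with their analytifications. We denote by $\bP(E)$ the projective bundle of rank one quotients of $E$. We use the basic properties of ample and nef bundles from \cite[Sections 6.1 and 6.2]{Lazarsfeld}: globally generated bundles are nef, pullbacks and extensions of nef bundles are nef, and the tensor product of a nef bundle with an ample line bundle is ample.

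\section{Background}

\subsection{Convexity}

For a smooth real function $\psi$ on a complex manifold we denote by $\cL(\psi)$ its Levi form, viewed as a Hermitian quadratic form on the holomorphic tangent bundle. The following notions are taken from \cite{AG,DF,Peternell}.

\begin{definition}
Let $M$ be a complex manifold of dimension $n$.
\begin{enumerate}
\item A smooth function is \defterm{$q$-convex} if its Levi form has at least $n-q+1$ positive eigenvalues at every point.
\item A function is \defterm{$q$-convex with corners} if it is locally the maximum of finitely many $q$-convex functions.
\item $M$ is \defterm{$q$-complete} if it has a $q$-convex exhaustion function. It is \defterm{$q$-convex} (respectively, \defterm{$q$-convex with corners}) if it has a continuous exhaustion function which is $q$-convex (respectively, $q$-convex with corners) outside a compact set.
\end{enumerate}
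\end{definition}

Thus $1$-complete means Stein. Each of the three conditions in (3) implies the next one, and all of them become weaker as $q$ grows.

\subsection{Curvature}

Let $E$ be a holomorphic vector bundle with a Hermitian metric $h$. We write $h(v)=|v|^2$ and denote by $\nabla$ the Chern connection. For $v\in E_x$ let $\Theta_h(v)$ be the Hermitian form
\[\tau\longmapsto \langle \nabla^2(\tau,\overline{\tau})v,v\rangle\]
on the tangent space at $x$. The metric is \defterm{Griffiths positive} if $\Theta_h(v)$ is positive definite for every $v\neq 0$; Griffiths semipositive and negative metrics are defined similarly. We use the following standard facts (see \cite[Chapter V, \S14 and Chapter VII, \S6]{Demailly}):
\begin{itemize}
\item For a subbundle with the induced metric, the form attached to $v$ is at most $\Theta_h(v)$.
\item For a quotient bundle with the quotient metric, the form attached to $v$ is at least $\Theta_h(\tilde{v})$, where $\tilde{v}$ is the orthogonal lift of $v$.
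\item The dual of a Griffiths negative metric is Griffiths positive.
\item Tensoring with a line bundle of curvature $\theta$ adds $|v|^2\theta$ to the form attached to $v$.
\end{itemize}
For a holomorphic section $s$ we have $\partial|s|^2(\tau)=\langle\nabla_\tau s,s\rangle$ and
\begin{equation}\label{eq:Levi}
\cL(|s|^2)(\tau)=|\nabla_\tau s|^2-\Theta_h(s)(\tau).
\end{equation}

The next statement is the argument of \cite{Griffiths}.

\begin{lemma}\label{lm:Griffiths}
Let $(E,h)$ be a Hermitian bundle of rank $r$ on a compact complex manifold $X$, and let $Z$ be the zero locus of a section $s$. Suppose that for every $v\neq 0$ the form $\Theta_h(v)$ is positive definite on a subspace of codimension at most $j$. Then $X\setminus Z$ is $(r+j)$-complete.
\end{lemma}
\begin{proof}
The function $\psi=-\log|s|^2$ exhausts $X\setminus Z$. By \eqref{eq:Levi} we have
\[\cL(\psi)(\tau)=\frac{\Theta_h(s)(\tau)}{|s|^2}-\frac{|\nabla_\tau s|^2|s|^2-|\langle\nabla_\tau s,s\rangle|^2}{|s|^4}.\]
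The last fraction vanishes on the subspace $\{\tau\mid \nabla_\tau s\in\C s\}$, which has codimension at most $r-1$. Hence $\cL(\psi)$ is positive definite on a subspace of codimension at most $r+j-1$.
\end{proof}

\subsection{The affine bundle of a section}

The following construction underlies the Lefschetz theorem for ample bundles \cite[Section 7.1]{Lazarsfeld}. We record its consequence for coherent analytic sheaves, which need not extend across $Z$.

\begin{proposition}\label{prop:affinebundle}
Let $E$ be an ample bundle of rank $r$ on a smooth projective variety $X$, let $s$ be a nonzero section, and let $U$ be the complement of its zero locus. Put
\[A=\{(x,\xi)\mid x\in X,\ \xi\in E_x^\vee,\ \xi(s(x))=1\}.\]
Then $A$ is an affine variety, and $p\colon A\rightarrow U$ is a torsor under a vector bundle of rank $r-1$. Moreover, $\rH^i(U,\cF)=0$ for every coherent analytic sheaf $\cF$ on $U$ and every $i\geq r$.
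\end{proposition}
\begin{proof}
The section $s$ defines a section of the ample line bundle $\cO(1)$ on $\bP(E)$, whose nonvanishing locus is $A$. So $A$ is affine. It is a torsor under the annihilator of $s$ in $E^\vee|_U$.

Small Stein open subsets of $U$ have Stein preimages, so coherent analytic sheaves on $A$ have no higher direct images under $p$. Set $\cK^a=p_*(p^*\cF\otimes\Omega^a_{A/U})$. By the Leray spectral sequence and Cartan's Theorem B, the sheaves $\cK^a$ have no higher cohomology on $U$. The natural map $\cF\otimes_{\cO_U} p_*\Omega^a_{A/U}\rightarrow\cK^a$ is an isomorphism, since both sides are right exact in $\cF$ and $\cF$ is locally finitely presented. Locally on $U$ the map $p$ is a projection with fiber $\C^{r-1}$, and radial integration in the fibers gives an $\cO_U$-linear contracting homotopy of the augmented de Rham complex $\cO_U\rightarrow p_*\Omega^\bullet_{A/U}$. Tensoring with $\cF$ therefore gives an acyclic resolution
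\[0\longrightarrow\cF\longrightarrow\cK^0\longrightarrow\dots\longrightarrow\cK^{r-1}\longrightarrow 0,\]
which implies the vanishing.
\end{proof}

\begin{remark}\label{rmk:nocompact}
A projective variety of dimension $e$ carries a coherent sheaf with nonzero $\rH^e$. So $U$ contains no compact subvariety of dimension at least $r$. If the zero scheme has codimension $r$, it is an ample subscheme in the sense of Ottem \cite{Ottem}.
\end{remark}

\section{An obstruction to convexity}

In this section we give a condition on the normal bundle of a zero locus which prevents the complement from being convex.

\subsection{Negative directions with corners}

\begin{definition}\label{def:negative}
Let $N$ be a holomorphic vector bundle on a compact complex manifold $Z$ and let $j\geq 1$. We say that $N$ has \defterm{$j$ negative directions with corners} if there are finitely many Hermitian metrics $h_1,\dots,h_e$ on $N$ with the following property: whenever $v\neq 0$ and $h_a(v)=\max_b h_b(v)$, the form $\Theta_{h_a}(v)$ has at least $j$ negative eigenvalues.
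\end{definition}

\begin{lemma}\label{lm:split}
Let $N=M_1\oplus\dots\oplus M_r$, where each $M_a$ is a Hermitian line bundle whose curvature $\theta_a$ has at least $j$ negative eigenvalues at every point. Then $N$ has $j$ negative directions with corners.
\end{lemma}
\begin{proof}
For $\eta>0$ and $1\leq a\leq r$ set $h_a(v)=|v_a|^2+\eta\sum_b|v_b|^2$. Then $h_a(v)=\max_b h_b(v)$ if and only if $|v_a|\geq |v_b|$ for all $b$. For such $v\neq 0$ we have
\[\frac{\Theta_{h_a}(v)}{|v_a|^2}=\theta_a+\eta\sum_b\frac{|v_b|^2}{|v_a|^2}\,\theta_b,\]
and the coefficients in the sum lie in $[0,1]$. Since $Z$ is compact, for small $\eta$ all these forms have at least $j$ negative eigenvalues.
\end{proof}

\begin{lemma}\label{lm:open}
Let $T$ be a complex manifold and $N$ a holomorphic vector bundle on $Z\times T$. The set of $t\in T$ such that $N_t$ has $j$ negative directions with corners is open in the classical topology.
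\end{lemma}
\begin{proof}
Take metrics $h_a$ on $N_{t_0}$ as in Definition~\ref{def:negative} and extend them smoothly to $N$. Suppose that they fail the condition on $N_{t_\nu}$ for a sequence $t_\nu\rightarrow t_0$. Passing to a subsequence, we get an index $a$ and vectors $v_\nu$ of $N_{t_\nu}$, converging to a vector $v$ of $N_{t_0}$, such that $h_a(v_\nu)=\max_b h_b(v_\nu)=1$ and $\Theta_{h_a}(v_\nu)$ has fewer than $j$ negative eigenvalues along $Z$. Both properties pass to the limit $v$, which is a contradiction.
\end{proof}

\subsection{A maximum principle}

\begin{proposition}\label{prop:obstruction}
Let $X$ be a compact connected complex manifold, $E$ a holomorphic vector bundle of rank $r$ on $X$, and $s$ a section transverse to the zero section, with nonempty zero locus $Z$. Suppose that $E|_Z$ has $j$ negative directions with corners. Then for every surjective holomorphic map $g\colon X'\rightarrow X$ from a compact connected complex manifold, $g^{-1}(X\setminus Z)$ is not $(r+j-1)$-convex with corners.
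\end{proposition}
\begin{proof}
Put $\ell=r+j-1$. Extend the metrics $h_a$ of Definition~\ref{def:negative} from $E|_Z$ to $E$, and set $f_a=h_a(s)$ and $f=\max_a f_a$.

\textit{Step 1: There is $\varepsilon>0$ such that through every point $x$ with $0<f(x)<\varepsilon$ passes a germ of complex submanifold $\Sigma$ of dimension $\ell$ on which $f\geq f(x)$.}

Otherwise there are points $x_\nu\notin Z$, converging to a point $z\in Z$, through which no such germ passes. After passing to a subsequence we may assume that $f(x_\nu)=f_a(x_\nu)$ for a fixed $a$, and that $v_\nu=s(x_\nu)/\sqrt{f_a(x_\nu)}$ converges to a vector $v\in E_z$. Then $h_a(v)=\max_b h_b(v)=1$. So $\Theta_{h_a}(v)$ is negative definite on a subspace $B\subset T_zZ$ of dimension $j$.

Let $\nabla$ be the Chern connection of $h_a$. By transversality the map $\nabla s\colon TX\rightarrow E$ is surjective at $z$ with kernel $T_zZ$, so its kernel is a smooth subbundle near $z$. Choose a complement $C$ of $T_zZ$ in $T_zX$, and subspaces $B_\nu\subset\ker(\nabla s)_{x_\nu}$ and $C_\nu\subset T_{x_\nu}X$ converging to $B$ and $C$. Fix a Hermitian metric on $X$. By \eqref{eq:Levi} there is $\kappa>0$ such that for all large $\nu$, all $\beta\in B_\nu$ and all $\gamma\in C_\nu$ we have
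\begin{align*}
\cL(f_a)(\beta+\gamma)&=h_a(\nabla_\gamma s)-f_a(x_\nu)\,\Theta_{h_a}(v_\nu)(\beta+\gamma)\\
&\geq \kappa|\gamma|^2+f_a(x_\nu)\left(\kappa|\beta|^2-\kappa^{-1}|\beta||\gamma|-\kappa^{-1}|\gamma|^2\right).
\end{align*}
As $f_a(x_\nu)$ is positive and tends to $0$, the form $\cL(f_a)$ is positive definite on $\Pi=B_\nu\oplus C_\nu$ for large $\nu$. Moreover, $\partial f_a$ is nonzero on $\Pi$, because $\nabla s$ maps $C_\nu$ onto $E_{x_\nu}$.

Fix such a $\nu$, choose holomorphic coordinates centered at $x_\nu$, and view $\Pi$ as a linear subspace of dimension $r+j$. The Taylor expansion on $\Pi$ reads
\[f_a(w)=f_a(x_\nu)+2\operatorname{Re}\lambda(w)+\cL(f_a)(w)+o(|w|^2),\]
where $\lambda$ is a holomorphic polynomial with $\lambda(0)=0$ and nonzero linear part. The germ $\Sigma=\{\lambda=0\}\subset\Pi$ is smooth of dimension $\ell$, and on it $f\geq f_a\geq f_a(x_\nu)=f(x_\nu)$. This contradicts the choice of $x_\nu$.

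\textit{Step 2: Conclusion.}

Let $n=\dim X$, $n'=\dim X'\geq n$, $f'=f\circ g$ and $U'=\{f'>0\}=g^{-1}(X\setminus Z)$. Suppose that $\psi$ is a continuous exhaustion function on $U'$ which is $\ell$-convex with corners outside a compact set. Shrink $\varepsilon$ so that the set $\{f'\geq\varepsilon\}$ is nonempty and contains this compact set. Since $U'$ is a proper nonempty open subset of the connected manifold $X'$, it is not compact, and $\psi$ is unbounded. So there is $0<\delta<\varepsilon$ with
\[\max_{\{f'\geq\delta\}}\psi>\max_{\{f'\geq\varepsilon\}}\psi.\]
The maximum on the left is attained at a point $x'$ with $\delta\leq f'(x')<\varepsilon$. Let $\Sigma$ be the germ through $g(x')$ given by Step 1. Then $g^{-1}(\Sigma)\subset\{f'\geq\delta\}$.

Near $x'$ there is an $\ell$-convex function $\psi'\leq\psi$ with $\psi'(x')=\psi(x')$. It is strictly plurisubharmonic on a germ of submanifold $\Gamma$ through $x'$ of dimension $n'-\ell+1$. The analytic set $\Gamma\cap g^{-1}(\Sigma)$ is cut out in $\Gamma$ by $n-\ell$ equations, so it has positive dimension at $x'$. Choose a nonconstant holomorphic disc in this set, centered at $x'$. The pullback of $\psi'$ to the disc is subharmonic with a maximum at the center, hence constant. But it is strictly subharmonic wherever the disc is immersed. This is a contradiction.
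\end{proof}

\section{Construction of the zero loci}

In this section we construct an algebraic family of triples $(X,E,s)$ whose general member has $E$ ample, and in which the normal bundle specializes to a bundle as in Lemma~\ref{lm:split}. We fix integers $r\geq 2$ and $r<q\leq 2r-1$ and use the following notation:
\begin{itemize}
\item $d=q-r+1$, so that $2\leq d\leq r$, and $r=r_1+\dots+r_d$ is a decomposition into positive integers.
\item $Y=(\bP^1)^d$, with points $y=(y_1,\dots,y_d)$. The line bundle $H_i$ is the pullback of $\cO(1)$ from the $i$-th factor, and $H=H_1\otimes\dots\otimes H_d$.
\item $\omega_i$ is the curvature of the Fubini--Study metric on $H_i$, and $\omega=\sum_i\omega_i$.
\end{itemize}

\subsection{A family of bundles on a product of lines}

Put $k_i=qr_i$ and consider the vector spaces
\[W_i=\C^2\otimes\C^{k_i},\qquad W=\bigoplus_{i=1}^d W_i,\qquad V=\C^{(q+1)r}.\]
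The tautological sequence $0\rightarrow H_i^{-1}\rightarrow\C^2\otimes\cO_Y\rightarrow H_i\rightarrow 0$ gives a subbundle $S_i=H_i^{-1}\otimes\C^{k_i}$ of $W_i\otimes\cO_Y$ with quotient $H_i^{\oplus k_i}$. The bundle $S=\bigoplus_i S_i$ has rank $qr$.

Let $T\subset\Hom(W,V)$ be the Zariski open set of maps $\varphi$ whose restriction to every fiber of $S$ is injective. For $\varphi\in T$ we define a vector bundle $N_\varphi$ of rank $r$ by
\begin{equation}\label{eq:Steiner}
0\longrightarrow S\stackrel{\varphi}{\longrightarrow} V\otimes\cO_Y\longrightarrow N_\varphi\longrightarrow 0.
\end{equation}
These bundles form an algebraic vector bundle on $Y\times T$. For every $i$ the restriction of $\varphi$ to $W_i$ induces a morphism
\begin{equation}\label{eq:rho}
\rho_i\colon H_i^{\oplus k_i}=(W_i\otimes\cO_Y)/S_i\longrightarrow N_\varphi.
\end{equation}
Let $T^\circ\subset T$ be the Zariski open set where $\rho_1,\dots,\rho_d$ are all surjective.

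\begin{proposition}\label{prop:family}
The family $N_\varphi$ has the following properties:
\begin{enumerate}
\item There is $\varphi_0\in T$ with $N_{\varphi_0}\cong\bigoplus_i (H_i^{q})^{\oplus r_i}$.
\item The set $T^\circ$ is nonempty.
\item For $\varphi\in T^\circ$ the bundle $N_\varphi$ is Griffiths positive.
\end{enumerate}
\end{proposition}
\begin{proof}$ $
\begin{enumerate}
\item On $\bP^1$ we have the evaluation sequence
\begin{equation}\label{eq:evaluation}
0\longrightarrow\cO(-1)^{\oplus b}\longrightarrow\rH^0(\cO(b))\otimes\cO\longrightarrow\cO(b)\longrightarrow 0
\end{equation}
for every $b\geq 1$. Its first map is a matrix of linear forms, so it is the restriction of a linear map $\C^2\otimes\C^b\rightarrow\C^{b+1}$. Take $b=q$ and form the direct sum over $i$ of $r_i$ copies of this sequence on the $i$-th factor.

\item For $\xi\in V^\vee$ let $w_i\in W_i^\vee$ be the components of $\varphi^\vee\xi$, regarded as $2\times k_i$ matrices. The covector $\xi$ lies in the fiber of $N_\varphi^\vee$ at $y$ if and only if each $w_i$ vanishes on the fiber of $S_i$ at $y$. In that case every $w_i$ has rank at most one. So if $\rho_i$ is not surjective, there is $\xi\neq 0$ such that $\varphi^\vee\xi$ lies in the cone
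\[D_i=\{w\in W^\vee\mid w_i=0,\ \operatorname{rk} w_a\leq 1\text{ for all }a\neq i\}.\]
The codimension of this cone is
\[2k_i+\sum_{a\neq i}(k_a-1)=qr+k_i-(d-1)\geq qr+q-d+1=\dim V.\]
For fixed $\xi\neq 0$ the linear map $\varphi\mapsto\varphi^\vee\xi$ is surjective. Hence the variety of pairs $(\varphi,\C\xi)$ with $\varphi^\vee\xi\in D_i$ has dimension at most $\dim\Hom(W,V)-1$, and a general $\varphi$ belongs to no such pair. As $T$ is nonempty by (1), so is $T^\circ$.

\item The maps $\rho_i^\vee$ embed $N_\varphi^\vee$ as a subbundle of $\bigoplus_i (H_i^{-1})^{\oplus k_i}$, and each of them is injective on every fiber. For the induced metric the form attached to $\xi\neq 0$ is at most $-\sum_i|\rho_i^\vee\xi|^2\omega_i$, which is negative definite. So $N_\varphi^\vee$ is Griffiths negative.\qedhere
\end{enumerate}
\end{proof}

Fix an integer $m\geq 3d$. Let $\mu\colon Y\rightarrow Y$ be the map which raises the homogeneous coordinates on each factor to the $m$-th power, so that $\mu^*H_i\cong H_i^m$. We set
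\[F_\varphi=\mu^*N_\varphi.\]

\begin{lemma}\label{lm:nef}
For $\varphi\in T^\circ$ the bundle $F_\varphi\otimes H^{-3}$ is nef.
\end{lemma}
\begin{proof}
By \eqref{eq:rho} the bundle $F_\varphi\otimes H_i^{-m}$ is globally generated for every $i$. So the line bundles $\cO(1)\otimes H_i^{-m}$ on $\bP(F_\varphi)$ are nef, and hence so is their product $\cO(d)\otimes H^{-m}$. Since $m\geq 3d$, the line bundle $(\cO(1)\otimes H^{-3})^{d}$ is nef.
\end{proof}

Note that the same twist works for all $\varphi\in T^\circ$, however close $\varphi$ is to $\varphi_0$.

\subsection{The ambient variety}\label{sect:ambient}

Let $P=\mu^*S^\vee=\bigoplus_i (H_i^m)^{\oplus k_i}$. Pulling back and dualizing \eqref{eq:Steiner} we get
\[0\longrightarrow F_\varphi^\vee\longrightarrow V^\vee\otimes\cO_Y\longrightarrow P\longrightarrow 0.\]
Let $R=\rH^0(Y,P\otimes H)\oplus\C^e$ for an arbitrary $e\geq 0$, so that
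\begin{equation}\label{eq:dimR}
\dim R=qr(m+2)2^{d-1}+e.
\end{equation}
Evaluation of sections, extended by zero on $\C^e$, defines a surjection $R\otimes H^{-1}\rightarrow P$. Denote its kernel by $K$.

\begin{lemma}\label{lm:kernel}
The bundle $K\otimes H^2$ is globally generated.
\end{lemma}
\begin{proof}
The bundle $K\otimes H$ is the direct sum of $\cO_Y^{\oplus e}$ and of the kernels of the evaluation maps of the line bundles appearing in $P\otimes H$. Each of these evaluation maps is a tensor product of surjections \eqref{eq:evaluation}, one for each factor of $Y$. Its kernel is therefore a quotient of a direct sum of copies of $H_1^{-1},\dots,H_d^{-1}$. The claim follows since $H$ and $H\otimes H_i^{-1}$ are globally generated.
\end{proof}

For $\varphi\in T$ define the vector bundle
\[G_\varphi=(V^\vee\otimes\cO_Y)\times_P(R\otimes H^{-1}).\]
Its two projections give exact sequences
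\begin{gather}
0\longrightarrow F_\varphi^\vee\longrightarrow G_\varphi\longrightarrow R\otimes H^{-1}\longrightarrow 0,\label{eq:G1}\\
0\longrightarrow K\longrightarrow G_\varphi\longrightarrow V^\vee\otimes\cO_Y\longrightarrow 0.\label{eq:G2}
\end{gather}
The first sequence will provide the section and the second one will provide ampleness.

\begin{definition}
For $\varphi\in T$ let $X_\varphi=\bP(G_\varphi)$, with projection $\pi\colon X_\varphi\rightarrow Y$, and let $E_\varphi=\pi^*F_\varphi\otimes\cO(1)$. Let $s_\varphi$ be the section of $E_\varphi$ given by the composite
\[\pi^*F_\varphi^\vee\longrightarrow\pi^*G_\varphi\longrightarrow\cO(1).\]
We denote by $Z_\varphi$ its zero scheme and by $U_\varphi$ the complement of $Z_\varphi$.
\end{definition}

The variety $X_\varphi$ is smooth, projective and rational, of dimension $d+r+\dim R-1=q+\dim R$.

\begin{proposition}\label{prop:ambient}
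For $\varphi\in T$ we have:
\begin{enumerate}
\item The section $s_\varphi$ is transverse to the zero section, $Z_\varphi\cong Y\times\bP(R)$, and
\[E_\varphi|_{Z_\varphi}\cong(F_\varphi\otimes H^{-1})\boxtimes\cO_{\bP(R)}(1).\]
\item The line bundle $L_\varphi=\cO(1)\otimes\pi^*H^3$ is ample, and
\begin{equation}\label{eq:factorization}
E_\varphi\cong\pi^*(F_\varphi\otimes H^{-3})\otimes L_\varphi.
\end{equation}
\item If $\varphi\in T^\circ$, then $E_\varphi$ is ample and $U_\varphi$ is $q$-complete.
\end{enumerate}
\end{proposition}
\begin{proof}$ $
\begin{enumerate}
\item The scheme $Z_\varphi$ parametrizes the rank one quotients of $G_\varphi$ which kill $F_\varphi^\vee$. By \eqref{eq:G1} it is the projective subbundle $\bP(R\otimes H^{-1})\cong Y\times\bP(R)$. It is smooth of codimension $r$, which gives transversality. The line bundle $\cO(1)$ restricts to $H^{-1}\boxtimes\cO_{\bP(R)}(1)$.

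\item By \eqref{eq:G2} and Lemma~\ref{lm:kernel} the bundle $G_\varphi\otimes H^2$ is an extension of globally generated bundles, so it is nef. Hence $G_\varphi\otimes H^3$ is ample, which means that $L_\varphi$ is ample. The isomorphism \eqref{eq:factorization} follows from the definitions.

\item Ampleness follows from (2) and Lemma~\ref{lm:nef}. By \eqref{eq:rho} the bundle $F_\varphi\otimes H^{-3}$ is a quotient of $(H_1^m\otimes H^{-3})^{\oplus k_1}$. Equip the latter with the metric obtained from the Fubini--Study metrics on the $H_i$. For the quotient metric the form attached to $v$ is at least
\[|v|^2\Big((m-3)\omega_1-3\sum_{i\geq 2}\omega_i\Big).\]
Choose a metric of positive curvature on $L_\varphi$ and give $E_\varphi$ the product metric via \eqref{eq:factorization}. For every nonzero vector of $E_\varphi$ the resulting form is positive definite on the subspace $\{dy_2=\dots=dy_d=0\}$, which has codimension $d-1$. By Lemma~\ref{lm:Griffiths} the manifold $U_\varphi$ is $(r+d-1)$-complete, and $r+d-1=q$.\qedhere
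\end{enumerate}
\end{proof}

\section{Proofs of the main theorems}

In this section we apply the obstruction to the members of the family near the split bundle, and then compare them with their Galois conjugates.

\subsection{Failure of convexity}

\begin{theorem}\label{thm:main}
For every $m\geq 3d$ and $e\geq 0$ there is a classical open neighborhood $\Omega\subset T$ of $\varphi_0$ such that for every $\varphi\in\Omega\cap T^\circ$ the following hold:
\begin{enumerate}
\item $E_\varphi$ is ample of rank $r$, and $Z_\varphi$ is smooth and connected of codimension $r$.
\item $U_\varphi$ is $q$-complete.
\item For every surjective holomorphic map $g\colon X'\rightarrow X_\varphi$ from a compact connected complex manifold, $g^{-1}(U_\varphi)$ is not $(q-1)$-convex with corners.
\end{enumerate}
The set $\Omega\cap T^\circ$ is nonempty. In particular, Theorem~\ref{mainthm:zeroloci} holds for all $n\geq q+qr(3d+2)2^{d-1}$.
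\end{theorem}
\begin{proof}
By Propositions~\ref{prop:family}(1) and \ref{prop:ambient}(1), the restriction of $E_{\varphi_0}$ to $Y\times\bP(R)$ is a direct sum of line bundles of the form
\[(H_i^{mq}\otimes H^{-1})\boxtimes\cO_{\bP(R)}(1).\]
The Fubini--Study curvature of such a line bundle is negative definite along the $d-1$ factors of $Y$ other than the $i$-th one. By Lemma~\ref{lm:split} the restriction has $d-1$ negative directions with corners.

The bundles $(F_\varphi\otimes H^{-1})\boxtimes\cO_{\bP(R)}(1)$ form a holomorphic family on $Y\times\bP(R)$ parametrized by $T$. By Lemma~\ref{lm:open} they have $d-1$ negative directions with corners for all $\varphi$ in a neighborhood $\Omega$ of $\varphi_0$. Proposition~\ref{prop:obstruction} with $j=d-1$ now gives (3), since $r+j-1=q-1$. Statements (1) and (2) are contained in Proposition~\ref{prop:ambient}.

The set $T^\circ$ is a nonempty Zariski open subset of a vector space, so it meets $\Omega$. Finally, take $m=3d$. By \eqref{eq:dimR}, as $e$ varies, $\dim X_\varphi=q+\dim R$ takes every value in the stated range.
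\end{proof}

\begin{example}
Let $r=2$, so that $q=3$ and $d=2$, and take $m=6$ and $e=0$. Then $\dim R=96$, the variety $X_\varphi$ is a $\bP^{97}$-bundle over $\bP^1\times\bP^1$, and $Z_\varphi=\bP^1\times\bP^1\times\bP^{95}$. For $\varphi\in\Omega\cap T^\circ$ the normal bundle of $Z_\varphi$ is an ample deformation of
\[\cO(17,-1,1)\oplus\cO(-1,17,1),\]
and the complement of $Z_\varphi$ is $3$-complete but not $2$-convex. Since $\Omega\cap T^\circ$ contains points with coordinates in $\Q(\sqrt{-1})$, there are such examples over a number field.
\end{example}

\begin{corollary}\label{cor:affine}
For every $r\geq 2$ there is a smooth quasi-projective variety satisfying conditions (1)--(3) of Theorem~\ref{mainthm:affine}.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $q=2r-1$, and then apply Proposition~\ref{prop:affinebundle} to $U_\varphi$.
\end{proof}

\subsection{Conjugate varieties}

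\begin{theorem}\label{thm:galois}
For every sufficiently large $m$ and every $e\geq 0$ there are $\varphi\in\Omega\cap T^\circ$ and $\sigma\in\Aut(\C)$ such that $E_\varphi^\sigma$ is Griffiths positive, $U_\varphi^\sigma$ is $r$-complete, and the pairs $(X_\varphi,Z_\varphi)$ and $(X_\varphi^\sigma,Z_\varphi^\sigma)$ are diffeomorphic.
\end{theorem}
\begin{proof}
The varieties $T$ and $T^\circ$ and the family $(X_\varphi,E_\varphi,s_\varphi)$ over $T$ are defined over $\Q$. Call $\varphi$ \emph{generic} if its matrix entries are algebraically independent over $\Q$. Generic points are dense in the classical topology and lie in $T^\circ$, and any two of them are related by an automorphism of $\C$.

Fix a generic point $\varphi_1$. By Proposition~\ref{prop:family}(3) and compactness there are a metric $h$ on $N_{\varphi_1}$ and a constant $c>0$ with $\Theta_h(v)\geq c|v|^2\omega$ for all $v$. Let $m\geq\max(3d,3/c)$. Since $\mu^*H\cong H^m$, the $m$-th root of the pullback of the Fubini--Study metric is a metric on $H$ with curvature $\mu^*\omega/m$. Together with $\mu^*h$ it defines a metric on $F_{\varphi_1}\otimes H^{-3}$ for which the form attached to $v$ is at least
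\[\Big(c-\frac{3}{m}\Big)|v|^2\mu^*\omega\geq 0.\]
By \eqref{eq:factorization} the bundle $E_{\varphi_1}$ is the tensor product of a Griffiths semipositive bundle and an ample line bundle. So it is Griffiths positive, and $U_{\varphi_1}$ is $r$-complete by Lemma~\ref{lm:Griffiths}.

Now let $\Omega$ be the neighborhood given by Theorem~\ref{thm:main} for these values of $m$ and $e$. Choose a generic $\varphi\in\Omega$ and an automorphism $\sigma$ with $\sigma(\varphi)=\varphi_1$. Then
\[(X_\varphi,E_\varphi,s_\varphi)^\sigma\cong(X_{\varphi_1},E_{\varphi_1},s_{\varphi_1}).\]
The pairs $(X_\varphi,Z_\varphi)$ form a smooth proper family over the connected manifold $T$, so they are all diffeomorphic by Ehresmann's theorem.
\end{proof}

\end{document}
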